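\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amsthm,framed,enumerate}
\usepackage{algorithm2e}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\norm}[1]{\left\|#1\right\|_2}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\tO}{\widetilde O}
\newcommand{\Exp}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Approximating statistical leverage is as hard as\\ approximating the determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{statistical leverage scores} of an $n\times d$ matrix can be approximated in time nearly linear in the number of its nonzero entries, plus the time needed to multiply two $d\times d$ matrices. We ask what this last term pays for when only constant accuracy is wanted and the input has short entries and polynomial condition number.
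Our main result is a randomized reduction that approximates the absolute value of the \emph{determinant} of such an $N\times N$ matrix to within a constant factor from $O(\log N)$ constant-factor approximations of a single leverage score. The same number of approximations of the coherence, or of low-accuracy solutions of linear systems, also suffices; the standard methods need about $N$ solutions. The reduction works in the bit model, preserves dimension up to logarithmic factors, and nearly preserves sparsity. Hence approximating one leverage score and approximating the determinant have the same complexity exponent. Combined with a recent solver of Kelner, the reduction approximates the determinant, or any prescribed eigenvalue of a symmetric matrix, in nearly quadratic bit complexity when the input is sparse. The analysis rests on a new trace estimator: for every Hermitian $H$, the signature of a sparse random modification of $H$ determines $\tr\arctan H$ to within $O(\log N)$. Extensions to traces of matrix products and to streaming environments are also described.
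\end{abstract}

\section{Introduction}
\label{sxn:intro}

Statistical leverage measures how much each row of a matrix influences its column space, and it supplies the sampling probabilities for many randomized matrix algorithms. Drineas, Magdon-Ismail, Mahoney, and Woodruff~\cite{DMMW12} showed that all leverage scores of an $n\times d$ matrix $A$ can be approximated in $O(nd\ln n)$ time plus a term that is roughly cubic in $d$. Later work~\cite{CW13,NN13,CSWZ23} reduced this to $\nnz(A)+d^{\omega}$ up to lower-order factors, where $\omega$ is the exponent of matrix multiplication. The first term is the size of the input. The second is the cost of factoring a sketch of $A$, and least-squares regression pays it too.

A factorization gives much more than leverage scores. For instance, it gives the determinant. One might therefore hope that a crude estimate of a leverage score, or a crude solution of one linear system, is cheaper than a determinant, at least for inputs of moderate condition number. For graph Laplacians the known running times look exactly like this. We prove that for general matrices there is no such gap. Any algorithm for the apparently easier problems can be used, as a black box and only logarithmically many times, to approximate the determinant.

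\subsection{Overview and definitions}

We begin with the quantities to be approximated.

\begin{definition}
Let $A\in\mathbb R^{n\times d}$ have rank $d$ and rows $A_{(1)},\ldots,A_{(n)}$. The \emph{leverage score} of row $i$ is $\ell_i=A_{(i)}(A^TA)^{-1}A_{(i)}^T$, and the \emph{coherence} of $A$ is $\max_i\ell_i$.
\end{definition}

\noindent All matrices passed to or from our algorithms have integer entries, and running times count bit operations on a random access machine. One parameter will control both the length of the entries and the conditioning.

\begin{definition}
Let $L\ge2$. An integer matrix with at least as many rows as columns is \emph{$L$-bounded} if all of its singular values lie in $[1/L,L]$.
\end{definition}

\noindent Such a matrix has entries of $O(\ln L)$ bits and condition number at most $L^2$. Our reductions can use any one of three subroutines.

\begin{definition}
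\label{def:oracle}
Fix a constant $\alpha\ge1$. An \emph{oracle} takes $L$ and an $L$-bounded matrix $A$ and performs one of the following tasks, the same one on every query.
\begin{enumerate}[(O1)]
\item Given $i$, return a number in $[\ell_i/\alpha,\alpha\ell_i]$.
\item Return the coherence of $A$ to within a factor $\alpha$.
\item For symmetric $A$ and a standard basis vector $e_i$, return $x$ with $\norm{Ax-e_i}\le1/100$.
\end{enumerate}
\end{definition}

\noindent We assume that the oracle is always correct. Each answer is used only to decide one bit, so an oracle that is correct with probability $2/3$ can be used instead by taking majority votes, at the price of a logarithmic factor.

We say that a problem \emph{can be solved in time $T$ on polynomially bounded inputs} if, for every fixed $a$, a randomized algorithm solves it in time $O(T)$ on $d^a$-bounded matrices with $d$ columns and $O(d)$ rows. The notation $\tO(\cdot)$ hides factors that are polynomial in the logarithms of the parameters and in the integer $t$ below.

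\subsection{Our main result}

The following theorem gives the accuracy and the cost of our main algorithm, Algorithm~\ref{alg:det} of Section~\ref{sxn:alg}.

\begin{theorem}
\label{thm:main}
Let $M$ be an $L$-bounded $N\times N$ matrix with $m$ nonzero entries, let $\epsilon\in(0,1/2]$, and let $t\ge1$ be an integer. Algorithm~\ref{alg:det} makes $O(\ln(NL/\epsilon))$ oracle queries and returns a number $\tilde D$ such that, with probability at least $0.8$,
\[
\bigl|\tilde D-\ln\abs{\det M}\bigr|\le\epsilon .
\]
Every query matrix is $(NL/\epsilon)^{O(t)}$-bounded, has $d=\tO(N/\epsilon)$ columns and $O(d)$ rows, and has
\begin{equation}
\label{eqn:size}
\tO\left(m/\epsilon+(N/\epsilon)^{1+1/t}\right)
\end{equation}
nonzero entries. The running time outside the oracle is also bounded by~(\ref{eqn:size}).
\end{theorem}

\noindent For dense matrices one takes $t=1$, and for sparse matrices one takes $t$ to be a large constant. The reverse reduction is easy, and we obtain an equivalence.

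\begin{corollary}
\label{cor:equiv}
On polynomially bounded inputs the following hold.
\begin{enumerate}[i.]
\item If one of (O1)--(O3) can be solved in time $d^c$, with $c\ge2$, then $\ln\abs{\det M}$ can be approximated to within $\epsilon$ in time $\tO((N/\epsilon)^c)$.
\item If one of (O1)--(O3) can be solved in time $\nnz(A)\,d^c$, with $c\ge0$, then $\ln\abs{\det M}$ can be approximated to within $\epsilon$ in time $O((m/\epsilon)^{1+\eta}(N/\epsilon)^c)$, for every fixed $\eta>0$.
\item Conversely, if $\ln\abs{\det M}$ can be approximated to within $1$ in time $N^c$ (respectively $mN^c$), then (O1) with $\alpha=2e^2$ can be solved in time $\tO(d^c)$ (respectively $\tO(\nnz(A)\,d^c)$).
\end{enumerate}
\end{corollary}

\noindent Thus a polynomial improvement of the $d^\omega$ term for leverage scores, coherence, or regression would be a polynomial improvement for the determinant. The reduction also gives new algorithms. A recent preprint of Kelner~\cite{Kel26} solves a nonsingular system of order $d$, with $m$ nonzero entries of logarithmic length and condition number $\kappa$, to relative residual $\epsilon$ in $\tO(md\ln(\kappa/\epsilon))$ bit operations. The next corollary is the only statement in this paper that uses that result.

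\begin{corollary}
\label{cor:sparse}
Fix $\eta>0$. Let $M$ be an $N\times N$ integer matrix with at most $m$ nonzero entries, $m\ge N$, each of magnitude $N^{O(1)}$.
\begin{enumerate}[i.]
\item If $M$ has condition number $N^{O(1)}$, then $\ln\abs{\det M}$ can be approximated to within $\epsilon$ in $O((m/\epsilon)^{1+\eta}N/\epsilon)$ bit operations.
\item If $M$ is symmetric, then for any given $k$ its $k$-th eigenvalue can be approximated to within $N^{-O(1)}$ in $O(m^{1+\eta}N)$ bit operations.
\end{enumerate}
Both algorithms succeed with probability at least $0.8$.
\end{corollary}

Our second theorem is the source of these results, and it involves no oracle. The \emph{signature} $\sig K$ of a Hermitian matrix is the number of its positive eigenvalues minus the number of its negative ones. A \emph{random phased permutation} is a matrix $U=\zeta D\Pi$, where $\zeta$ is uniform on the complex unit circle, $D$ is diagonal with uniform random signs, $\Pi$ is a uniform permutation matrix, and all these choices are independent.

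\begin{theorem}
\label{thm:sig}
Let $H$ be any Hermitian $n\times n$ matrix, let $U$ be a random phased permutation, and let
\begin{equation}
\label{eqn:K}
K=(I+U)^*H(I+U)+\mathrm i\,(U^*-U).
\end{equation}
There is an absolute constant $c_0$ such that for every $\delta\in(0,1/2)$, with probability at least $1-2\delta$,
\[
\abs{\frac\pi2\sig K-\tr\arctan H}\le\frac{4c_0\ln(n+2)}{\delta}
\qquad\mbox{and}\qquad
\sigma_{\min}(K)\ge\frac{\delta^2}{n^2}.
\]
\end{theorem}

\noindent The quantity being estimated can be of order $n$, and a single random quadratic form estimates it with an error of order $\sqrt n$. A single signature has logarithmic error. Note that $\nnz(K)\le4\nnz(H)+2n$.

\subsection{Significance and related work}

\textbf{Hardness in the bit model.}
Musco, Netrapalli, Sidford, Ubaru, and Woodruff~\cite{MNSUW18} reduced triangle detection to approximating determinants, other spectral sums, and leverage scores, all with inverse polynomial error. Their reductions say nothing about constant error. Bafna and Vyas~\cite{BV21} reduced the rank problem to low-accuracy linear systems, and for well-conditioned systems they start from a conjecture about well-conditioned rank. Kyng and Zhang~\cite{KZ17} reduced general linear systems to several structured classes. The last two works pass between problems that ask whether a matrix is close to singular. Theorem~\ref{thm:main} starts from a problem of a different kind, whose answer depends on every singular value and whose standard algorithms are no faster when the condition number is $2$. To our knowledge it is the first reduction from the determinant to polylogarithmically many low-precision linear systems or leverage scores.

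\textbf{Hardness in algebraic models.}
Baur and Strassen~\cite{BS83} proved that arithmetic circuits for the exact determinant are as large as circuits for matrix multiplication. Andrews~\cite{And22} proved a border rank lower bound for every nonzero polynomial in a determinantal ideal. Arguments of this kind differentiate the circuit or degenerate its input. They give no bound on the precision or conditioning of the hard instances, and they do not apply to algorithms that work with bits.

\textbf{Algorithms for determinants.}
The determinant is a product of $N$ pivots, each available from one linear system. Stochastic trace estimation~\cite{Hut89,MMMW21} also needs on the order of $N$ probes to reach constant additive error in $\ln\abs{\det M}$ when the spectrum is flat. One can often read the determinant off a single \emph{exact} solution~\cite{ABM99}, but its entries have about $N$ digits. For sparse matrices, Wiedemann's method~\cite{Wie86} takes $\tO(mN)$ operations over a finite field. Over the reals, the bit complexity bounds that we know for the problems in Corollary~\ref{cor:sparse} go through fast matrix multiplication, as does the solver of~\cite{PV21}, and they are superquadratic unless $\omega=2$.

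\textbf{Sources of the techniques.}
Logarithmic fluctuations of eigenvalue counts are well known for Haar unitary matrices~\cite{KS00} and for permutation matrices~\cite{Wie00}. We need them for a signed permutation times an \emph{arbitrary} unitary matrix. Our moment computation uses the fact that signed permutations act irreducibly on exterior powers, a property also exploited in~\cite{HPS18}. Lemma~\ref{lem:maslov} is a form of the classical relation between the Maslov index and the eta invariant~\cite{CLM94}. The chain of equations in Algorithm~\ref{alg:test} adapts the link between dichotomy and conditioning of boundary value problems~\cite{dHM87}, and is related to inverse-free spectral division~\cite{BDG97}. Testing rank with sparse random columns of graded density is an idea of Wiedemann~\cite{Wie86}, also used in~\cite{BV21}. We add a bound on the smallest singular value.

\subsection{Scope of our results}

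Theorem~\ref{thm:main} is a reduction, and it does not prove an unconditional lower bound on running time. It also falls short of deriving hardness from triangle detection. That would require $\epsilon=N^{-\Omega(1)}$, and then the factor $1/\epsilon$ in the dimension is too large. We do not determine the sign of the determinant, and we have made no attempt to minimize the logarithmic factors.

\subsection{Outline}

Section~\ref{sxn:prelim} collects notation and standard facts. Section~\ref{sxn:alg} describes our two algorithms, and Section~\ref{sxn:proofs} proves the results stated above. Section~\ref{sxn:traces} extends the main theorem to traces of matrix products. Section~\ref{sxn:discussion} discusses spanning trees and streaming environments.

\section{Preliminaries on linear algebra and conjugate functions}
\label{sxn:prelim}

\subsection{Basic linear algebra and notation}

We write $[n]=\{1,\ldots,n\}$, and $P_E$ for the orthogonal projection onto a subspace $E$. The eigenvalues of a symmetric matrix are ordered as $\lambda_1\le\cdots\le\lambda_n$. The \emph{real form} of a complex square matrix $X=X_1+\mathrm iX_2$ is $\left(\begin{smallmatrix}X_1&-X_2\\X_2&X_1\end{smallmatrix}\right)$. It has the singular values of $X$, each twice. If $X$ is Hermitian, the real form is symmetric and has the eigenvalues of $X$, each twice.

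Suppose that $A$ is obtained by appending a row $g^T$ to a matrix $A_0$ of full column rank, and let $q=g^T(A_0^TA_0)^{-1}g$. By the rank-one update formulas,
\begin{equation}
\label{eqn:update}
\mbox{the last row of $A$ has leverage }\frac q{1+q},\qquad \det(A^TA)=(1+q)\det(A_0^TA_0).
\end{equation}
For $A$ of full column rank we also use the augmented matrix
\[
T(A)=\begin{pmatrix}I&A\\A^T&0\end{pmatrix}.
\]
It satisfies $\abs{\det T(A)}=\det(A^TA)$. Each of its eigenvalues is $1$ or $(1\pm\sqrt{1+4\sigma^2})/2$ for a singular value $\sigma$ of $A$. For a row index $i$ of $A$, the $i$-th entry of $T(A)^{-1}e_i$ is $1-\ell_i$.

If the eigenvalues of $X$ are nonzero and have nonnegative real parts, we let $\Arg X$ be the sum of their arguments, each taken in $[-\pi/2,\pi/2]$. This function is continuous on the set of such matrices, and it agrees with the argument of $\det X$ modulo $2\pi$.

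\subsection{Kolmogorov's inequality}

We need one result from harmonic analysis, the weak-type bound for conjugate functions.

\begin{lemma}[Kolmogorov; see Chapter III of~\cite{Kat04}]
\label{lem:kolm}
There is an absolute constant $c_0$ with the following property. Let $f(z)=\sum_{k\ge1}a_kz^k$ with $\sum_k\abs{a_k}^2<\infty$, and let $\zeta$ be uniform on the unit circle. Then the boundary values of $f$ satisfy, for all $s>0$,
\[
\Prob\left[\,\abs{\operatorname{Im}f(\zeta)}>s\,\right]\le\frac{c_0}{s}\,\Exp\abs{\operatorname{Re}f(\zeta)} .
\]
\end{lemma}

\section{Our main algorithmic results}
\label{sxn:alg}

\subsection{Outline of our basic approach}

One leverage score tells us whether a matrix is nearly singular. This is information about a single singular value, and we must use it to add up the logarithms of $N$ of them. Averaging random samples loses a factor of $\sqrt N$. We avoid this loss by passing through an \emph{integer} that can be found exactly by binary search.

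There are three steps. First, a quadrature rule expresses $\ln\abs{\det M}$ through $\tr\arctan H$, where $H$ is block diagonal and its blocks contain scaled copies of $M$. Second, Theorem~\ref{thm:sig} replaces this trace by the signature of $K$. Third, we find the signature by asking, for logarithmically many $k$, whether there are at least $k$ negative eigenvalues. Each such question becomes one oracle query. We describe the last step first.

\subsection{Locating an eigenvalue with one query}

Let $G$ be a symmetric matrix and $E$ its negative eigenspace. If $S$ is a suitable random matrix with $k$ columns, then $P_ES$ has full column rank exactly when $\dim E\ge k$. We cannot form $P_E$, but the recurrence $(sI+G)x_j=(sI-G)x_{j-1}$, with $s>0$, contracts the positive eigenspace of $G$ and expands the negative one. A sequence that starts at $Sy$ and obeys such recurrences can therefore end near zero only if $P_ESy$ is small. Algorithm~\ref{alg:test} writes these conditions as one sparse matrix $B$ and asks the oracle whether $B$ is nearly singular.

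\begin{algorithm}[t]
\begin{framed}
\textbf{Input:} symmetric $G\in\mathbb Z^{n\times n}$ with $\norm G\le L$, $k\in[n]$, $\delta\in(0,1/2]$, and $t\ge1$.

\medskip
\textbf{Output:} ``negative'' or ``positive''.
\begin{enumerate}
\item Let $Q=\lceil n/\delta\rceil$ and $b=\lceil(n+1)^{1/t}\rceil$. Construct $S\in\mathbb Z^{n\times k}$ with independent columns. For column $j$, where $b^l\le j<b^{l+1}$, sample $\lceil nb^{-l}\ln(n/\delta)\rceil$ positions uniformly with replacement. Give each sampled position an independent uniform value in $[Q]$, and set the other entries to zero.
\item Let $s_1,\ldots,s_J$ list each of $1,2,4,\ldots,2^{\lfloor\log_2L\rfloor}$ exactly $r$ times. Let $B$ be the matrix, with $d=k+(J+1)n$ columns, that maps $z=(y,x_0,\ldots,x_J)$ to the blocks
\[
x_0-Sy,\qquad (s_jI+G)x_j-(s_jI-G)x_{j-1}\quad(j\in[J]),\qquad x_J .
\]
\item Draw $g$ uniformly from $[Q']^d$. Let $A$ consist of $w$ copies of $RB$, then $w$ copies of $I_d$, and then the row $g^T$. (For $r,w,Q',R$ see Eqn.~(\ref{eqn:param}).)
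\item With (O1) or (O2), estimate the last leverage score or the coherence of $A$, and \textbf{return} ``negative'' if the estimate is below $1/(2\alpha)$. With (O3), estimate the last leverage score by solving a system in $T(A)$, and \textbf{return} ``negative'' if the estimate is below $1/2$. Otherwise \textbf{return} ``positive''.
\end{enumerate}
\end{framed}
\caption{Testing the sign of the $k$-th eigenvalue.}
\label{alg:test}
\end{algorithm}

The parameters of the algorithm are
\begin{equation}
\label{eqn:param}
w=\lceil4\alpha^2\rceil,\quad
Z=3nQ(J+2)^2(8Qn^2)^t,\quad
Q'=\left\lceil\frac{5\sqrt{wd}}\delta\right\rceil,\quad
R=\left\lceil2\alpha\sqrt d\,Q'Z\right\rceil,
\end{equation}
and $r$ is the least positive integer with $3^r\ge nQR$. Since $R\le r^3(nL/\delta)^{O(t)}$, such an $r$ exists and $r=O(t\ln(nL/\delta))$.

\begin{theorem}
\label{thm:test}
With probability at least $1-2\delta$, Algorithm~\ref{alg:test} returns ``negative'' if $\lambda_k(G)<0$ and ``positive'' if $\lambda_k(G)\ge1$. For every $G$, its single query matrix is $(nL/\delta)^{O(t)}$-bounded, has $\tO(n)$ columns and at most a constant times as many rows, and has $\tO(\nnz(G)+n^{1+1/t})$ nonzero entries. The last bound also holds for the running time outside the oracle.
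\end{theorem}

\subsection{Approximating the determinant}

Algorithm~\ref{alg:det} combines the three steps. Its output is an affine function of the number of negative eigenvalues of one sparse random matrix.

\begin{algorithm}[t]
\begin{framed}
\textbf{Input:} an $L$-bounded $M\in\mathbb Z^{N\times N}$, $\epsilon\in(0,1/2]$, and $t\ge1$.

\medskip
\textbf{Output:} an estimate $\tilde D$ of $\ln\abs{\det M}$.
\begin{enumerate}
\item Let $\Gamma=\ln(2NL/\epsilon)$, $h=1/\lceil C_1\Gamma/\epsilon\rceil$, and $p=\lceil2\Gamma/h\rceil$, where $C_1$ is a large absolute constant. Let $H$ be the block diagonal matrix of order $n=2N(2p+1)$ with blocks
\[
\begin{pmatrix}I&a_jM\\a_jM^T&I\end{pmatrix},\qquad a_j=\sqrt2\,e^{jh},\qquad -p\le j\le p .
\]
\item Draw a random phased permutation $U$, and let $K$ be as in Eqn.~(\ref{eqn:K}). Compute a symmetric integer matrix $G$ that is entrywise within $2$ of $3200n^3$ times the real form of $K$, keeping structural zeros at zero.
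\item Find the number $\nu$ of negative eigenvalues of $G$ by binary search. Use $u=\lceil\log_2(2n+1)\rceil$ calls to Algorithm~\ref{alg:test}, each with $\delta=1/(20u)$.
\item \textbf{Return} $\tilde D=h\,(\nu-3n/4)$.
\end{enumerate}
\end{framed}
\caption{Approximating the determinant.}
\label{alg:det}
\end{algorithm}

\section{Proofs of our main theorems}
\label{sxn:proofs}

\subsection{Sketch of the proofs}

The error in Theorem~\ref{thm:sig} is exactly a difference of two ter, each of which is the argument of the characteristic polynomial of a random unitary matrix. We compute the second moment of the \emph{modulus} of this polynomial and find that it equals $n+1$. The logarithm of the modulus has mean zero, so its first absolute moment is $O(\ln n)$. The argument is the conjugate function of this logarithm, and Lemma~\ref{lem:kolm} transfers the bound to it. Theorem~\ref{thm:test} follows from bounds on the smallest singular values of $P_ES$ and of $B$. For Theorem~\ref{thm:main}, the quadrature error is exponentially small in $1/h$, and the logarithmic error in the signature is multiplied by $h$.

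\subsection{Proof of Theorem~\ref{thm:sig}}

Write $\theta(H)=\tr\arctan H$, and let $V=(I+\mathrm iH)(I-\mathrm iH)^{-1}$, which is unitary. The proof uses two lemmas. The first is deterministic.

\begin{lemma}
\label{lem:maslov}
Let $U$ be any unitary matrix for which $I+U$ and $I-UV$ are invertible, and define $K$ by Eqn.~(\ref{eqn:K}). Then
\begin{align}
\frac\pi2\sig K-\theta(H)&=\Arg(I+U)-\Arg(I-UV),\label{eqn:maslov}\\
\sigma_{\min}(K)&\ge\sigma_{\min}(I+U)\,\sigma_{\min}(I-UV).\label{eqn:gap}
\end{align}
\end{lemma}

\begin{lemma}
\label{lem:rigid}
Let $W$ be any fixed $n\times n$ unitary matrix and $U$ a random phased permutation. For all $s>0$ and $\rho\in(0,2]$,
\[
\Prob\left[\,\abs{\Arg(I-UW)}>s\,\right]\le\frac{c_0\ln(n+2)}s,
\qquad
\Prob\left[\sigma_{\min}(I-UW)<\rho\right]\le\frac{n\rho}2 .
\]
\end{lemma}

Apply Lemma~\ref{lem:rigid} to $W=V$ and to $W=-I$, with $s=2c_0\ln(n+2)/\delta$ and $\rho=\delta/n$. Each of the four bad events has probability at most $\delta/2$. When none of them occurs, Lemma~\ref{lem:maslov} gives both conclusions of the theorem.

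\paragraph{Proof of Lemma~\ref{lem:maslov}.}
The matrix $C=\mathrm i(I-U)(I+U)^{-1}$ is Hermitian and satisfies
\[
I+U=2(I-\mathrm iC)^{-1},\qquad U=(I-\mathrm iC)^{-1}(I+\mathrm iC),\qquad K=(I+U)^*(H+C)(I+U).
\]
By Sylvester's law of inertia, $\sig K=\sig(H+C)$. For $y\ge0$ let
\[
V_y=\bigl((1-y)I+\mathrm iH\bigr)\bigl((1+y)I-\mathrm iH\bigr)^{-1}.
\]
Then $V_0=V$, $\norm{V_y}<1$ for $y>0$, and $V_y\to-I$ as $y\to\infty$. Multiplying out gives
\[
(I-\mathrm iC)\bigl((1+y)I-\mathrm iH\bigr)-(I+\mathrm iC)\bigl((1-y)I+\mathrm iH\bigr)=2yI-2\mathrm i(H+C),
\]
and therefore
\begin{equation}
\label{eqn:factor}
I-UV_y=(I+U)\,\bigl(yI-\mathrm i(H+C)\bigr)\,\bigl((1+y)I-\mathrm iH\bigr)^{-1}.
\end{equation}
The case $y=0$ shows that $H+C$ is invertible. Hence
\[
\Phi(y)=\Arg(I-UV_y)-\Arg(I+U)-\Arg\bigl(yI-\mathrm i(H+C)\bigr)+\Arg\bigl((1+y)I-\mathrm iH\bigr)
\]
is defined and continuous on $[0,\infty)$. Taking determinants in Eqn.~(\ref{eqn:factor}) shows that its values are multiples of $2\pi$. It tends to $0$ as $y\to\infty$, so $\Phi(0)=0$. Since $\Arg(-\mathrm i(H+C))=-\frac\pi2\sig(H+C)$ and $\Arg(I-\mathrm iH)=-\theta(H)$, this is Eqn.~(\ref{eqn:maslov}).

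Next, use $(I+U)^*=U^*(I+U)$ and Eqn.~(\ref{eqn:factor}) at $y=0$ to write
\[
K=\mathrm i\,U^*(I-UV)(I-\mathrm iH)(I+U).
\]
As $\sigma_{\min}(I-\mathrm iH)\ge1$, Eqn.~(\ref{eqn:gap}) follows.

\paragraph{Proof of Lemma~\ref{lem:rigid}.}
We first show that
\begin{equation}
\label{eqn:moment}
\Exp\abs{\det(I-UW)}^2=n+1 .
\end{equation}
Expanding in principal minors,
\[
\det(I-\zeta D\Pi W)=\sum_{X\subseteq[n]}(-\zeta)^{\abs X}\Bigl(\prod_{a\in X}D_{aa}\Bigr)\det(\Pi W)_{X,X}.
\]
The products of signs for different sets $X$ are orthonormal. So the left side of Eqn.~(\ref{eqn:moment}) equals $\sum_X\Exp\abs{\det(\Pi W)_{X,X}}^2$. Up to the order of its rows, $(\Pi W)_{X,X}$ is $W_{Y,X}$ for a uniformly random set $Y$ of size $\abs X$. The columns of $W$ are orthonormal, so $\sum_Y\abs{\det W_{Y,X}}^2=1$ by the Cauchy--Binet formula. Thus $X$ contributes $1/\binom n{\abs X}$, and the sets of each size $0,\ldots,n$ contribute $1$ in total. This proves Eqn.~(\ref{eqn:moment}).

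Now fix $D$ and $\Pi$, let $w_1,\ldots,w_n$ be the eigenvalues of $D\Pi W$, and let $f(z)=\sum_j\ln(1-zw_j)$, with the principal branch of the logarithm. Then $f(0)=0$, and the $k$-th Taylor coefficient of $f$ has modulus at most $n/k$, so Lemma~\ref{lem:kolm} applies. Almost surely,
\[
\operatorname{Re}f(\zeta)=\ln\abs{\det(I-UW)},\qquad \operatorname{Im}f(\zeta)=\Arg(I-UW).
\]
The real part has mean zero over $\zeta$. Hence
\[
\Exp_\zeta\abs{\operatorname{Re}f(\zeta)}=2\,\Exp_\zeta\max\{\operatorname{Re}f(\zeta),0\}\le\Exp_\zeta\ln\left(1+\abs{\det(I-UW)}^2\right).
\]
By Jensen's inequality and Eqn.~(\ref{eqn:moment}), the average of the right side over $D$ and $\Pi$ is at most $\ln(n+2)$. Averaging the conclusion of Lemma~\ref{lem:kolm} over $D$ and $\Pi$ gives the first claim.

For the second claim, $I-UW$ is normal, so its singular values are the numbers $\abs{1-\zeta w_j}$. Each is below $\rho$ with probability $\frac2\pi\arcsin(\rho/2)\le\rho/2$, and a union bound finishes the proof.

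\subsection{Proof of Theorem~\ref{thm:test}}

Let $\mu=(8Qn^2)^{-t}$, and note that $\norm S\le nQ$. We again use two lemmas.

\begin{lemma}
\label{lem:frame}
Let $E\subseteq\mathbb R^n$ be a fixed subspace of dimension at least $k$. With probability at least $1-2\delta$,
\begin{equation}
\label{eqn:frame}
\norm{P_ESy}\ge\mu\norm y\qquad\mbox{for all }y\in\mathbb R^k .
\end{equation}
\end{lemma}

\begin{lemma}
\label{lem:chain}
If $\lambda_k(G)\ge1$, then $\sigma_{\min}(B)\le1/R$. If Eqn.~(\ref{eqn:frame}) holds with $E$ the negative eigenspace of $G$, then $\sigma_{\min}(B)\ge1/Z$.
\end{lemma}

Let $F=w(R^2B^TB+I)$ and $q=g^TF^{-1}g$. By Eqn.~(\ref{eqn:update}), the last row of $A$ has leverage $q/(1+q)$. Every other row occurs $w$ times, so its leverage is at most $1/w\le1/(4\alpha^2)$.

Suppose that $\lambda_k(G)<0$. By the two lemmas, with probability at least $1-2\delta$ we have $\sigma_{\min}(B)\ge1/Z$. Then $q\le dQ'^2Z^2/R^2\le1/(4\alpha^2)$, and \emph{every} leverage score of $A$ is at most $1/(4\alpha^2)$.

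Suppose instead that $\lambda_k(G)\ge1$. Then some unit vector $z$, chosen independently of $g$, has $R\norm{Bz}\le1$. By Cauchy--Schwarz,
\[
q\ge\frac{(g^Tz)^2}{z^TFz}\ge\frac{(g^Tz)^2}{2w}.
\]
Some entry of $z$ has magnitude at least $d^{-1/2}$. Given the other entries of $g$, at most $4\sqrt{wd}+1\le\delta Q'$ values of the corresponding entry of $g$ make $\abs{g^Tz}<2\sqrt w$. So with probability at least $1-\delta$ we have $q\ge2$, and the last leverage score is at least $2/3$.

An estimate from (O1) or (O2) is at most $1/(4\alpha)$ in the first case and at least $2/(3\alpha)$ in the second. For (O3), note that $\sigma_{\min}(A)\ge1$, so $\sigma_{\min}(T(A))\ge(\sqrt5-1)/2>1/2$. A residual of $1/100$ thus determines the last leverage score to within $1/50$, which separates $1/4$ from $2/3$. In all three cases the algorithm answers correctly.

\paragraph{Proof of Lemma~\ref{lem:frame}.}
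Let $S^{(j)}$ be column $j$ of $S$. Say that $j$ has \emph{level} $l$ if $b^l\le j<b^{l+1}$. Since $b^t>n$, all levels lie in $\{0,\ldots,t-1\}$. For $j$ of level $l$, let $P_j$ be the projection onto the orthogonal complement, within $E$, of the vectors $P_ES^{(i)}$ with $b^l\le i\le k$ and $i\ne j$. There are $k-b^l$ such vectors, so $P_j$ has rank at least $b^l$. Also, $P_j$ is independent of $S^{(j)}$.

Condition on $P_j$, and call $a\in[n]$ \emph{good} if $\norm{P_je_a}^2\ge1/(2n)$. These squared norms are at most $1$ and sum to the rank of $P_j$, and the indices that are not good contribute at most $1/2$ to the sum. Hence at least $b^l$ indices are good. The probability that column $j$ samples none of them is at most $e^{-\ln(n/\delta)}=\delta/n$. If it samples a good index $a$, condition also on its other entries. Distinct values of $S_{aj}$ give vectors $P_jS^{(j)}$ at distance at least $(2n)^{-1/2}$ from each other, so at most one of the $Q$ values gives $\norm{P_jS^{(j)}}<(8n)^{-1/2}$. Thus, with probability at least $1-2\delta$,
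\[
\norm{P_jS^{(j)}}\ge(8n)^{-1/2}\qquad\mbox{for all }j\in[k].
\]

Assume this event and fix $y$. Let $\rho=\norm{P_ESy}$ and $Y_l=\sum_{i<b^l}\abs{y_i}$, so that $Y_0=0$ and $Y_t\ge\norm y$. For $j$ of level $l$, the projection $P_j$ annihilates every other column of level at least $l$, and $\norm{P_jSy}\le\rho$. Since all columns have norm at most $Q\sqrt n$,
\[
(8n)^{-1/2}\abs{y_j}\le\rho+Q\sqrt n\,Y_l .
\]
Summing over the at most $n$ indices of level $l$ gives $Y_{l+1}\le4Qn^2(Y_l+\rho)$. Hence $Y_t\le(8Qn^2)^t\rho$, which is Eqn.~(\ref{eqn:frame}).

\paragraph{Proof of Lemma~\ref{lem:chain}.}
Suppose that $\lambda_k(G)\ge1$. The span of the eigenvectors with eigenvalue at least $1$ has codimension less than $k$, so it contains $x_0=Sy$ for some unit vector $y$. Within this span, define $x_j=(s_jI+G)^{-1}(s_jI-G)x_{j-1}$ for $j\in[J]$. All blocks of $Bz$ vanish except the last one, $x_J$. For $\lambda\in[1,L]$, each factor $\abs{s_j-\lambda}/(s_j+\lambda)$ is at most $1$, and the $r$ factors with $s_j\le\lambda<2s_j$ are at most $1/3$. Therefore $\norm{Bz}\le3^{-r}nQ\le1/R$, while $\norm z\ge1$.

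For the second claim, suppose that $\norm{Bz}\le1$, so that every block of $Bz$ has norm at most $1$. Let $P=P_E$ and $P^\perp=I-P$; both commute with $G$. For $\lambda<0$ and $s\ge1$ we have $\abs{s+\lambda}\le s-\lambda$ and $s-\lambda\ge1$. Solving block $j$ for $Px_{j-1}$ gives
\[
\norm{Px_{j-1}}\le\norm{Px_j}+1 .
\]
Since $\norm{x_J}\le1$, we get $\norm{Px_j}\le J+1$ for all $j$. Thus $\norm{PSy}\le J+2$, and Eqn.~(\ref{eqn:frame}) yields
\[
\norm y\le\frac{J+2}\mu,\qquad\norm{x_0}\le\frac{nQ(J+2)}\mu+1 .
\]
For $\lambda\ge0$ we have $\abs{s-\lambda}\le s+\lambda$ and $s+\lambda\ge1$. Solving block $j$ for $P^\perp x_j$ gives $\norm{P^\perp x_j}\le\norm{P^\perp x_{j-1}}+1$. Hence each of the $J+2$ blocks of $z$ has norm at most $3nQ(J+2)/\mu$, and $\norm z\le Z$.

\paragraph{Running Times.}
Each level has fewer than $b^{l+1}$ columns, so $\nnz(S)\le tbn\ln(n/\delta)+n=\tO(n^{1+1/t})$. We have $J=O(t\ln^2(nL/\delta))$, so $d=\tO(n)$, and $B$ has at most $2d$ rows and $O(J(\nnz(G)+n)+\nnz(S))$ nonzero entries. The same bounds hold for $A$ and $T(A)$ up to constant factors. Finally, $\sigma_{\min}(A)\ge1$ and $\norm A\le(nL/\delta)^{O(t)}$, whatever $G$ and the random choices are. All entries have $\tO(1)$ bits, and writing them down takes the claimed time.

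\subsection{Proof of Theorem~\ref{thm:main}}

We first bound the quadrature error.

\begin{lemma}
\label{lem:quad}
The matrix $H$ of Algorithm~\ref{alg:det} satisfies
\[
\abs{h\left(\frac n4-\frac2\pi\tr\arctan H\right)-\ln\abs{\det M}}\le N(\ln L)\left(7e^{-4/h}+2L^2e^{-2ph}\right).
\]
\end{lemma}

\begin{proof}
The eigenvalues of $H$ are $1\pm a_j\sigma$, where $\sigma$ runs over the singular values of $M$. For $a>0$ we have $(1+\mathrm i(1+a))(1+\mathrm i(1-a))=a^2+2\mathrm i$, so $\arctan(1+a)+\arctan(1-a)=\arctan(2/a^2)$. Let $\psi(x)=\arctan(e^{-2x})$ and $\Psi(x)=h\sum_{\abs j\le p}\psi(jh+x)$. Then
\begin{equation}
\label{eqn:sum}
h\tr\arctan H=\sum_\sigma\Psi(\ln\sigma).
\end{equation}
Since $\psi(x)+\psi(-x)=\pi/2$, we have $\Psi(0)=h(2p+1)\pi/4$, and so $\frac2\pi N\Psi(0)=hn/4$.

Next, $\psi'(x)=-\sech2x$, and $\int_{\mathbb R}\sech(2x)e^{-\mathrm i\xi x}\,dx=\frac\pi2\sech(\pi\xi/4)$. By Poisson summation and $h\le1$,
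\[
\Bigl|h\sum_{j\in\mathbb Z}\sech\bigl(2(jh+x)\bigr)-\frac\pi2\Bigr|\le\pi\sum_{l\ge1}\sech\frac{\pi^2l}{2h}\le7e^{-4/h}.
\]
For $\abs x\le\ln L$, the terms with $\abs j>p$ contribute at most $h\sum_{\abs j>p}2L^2e^{-2\abs jh}\le2L^2e^{-2ph}$. On this interval, therefore, $\abs{\Psi'(x)+\pi/2}\le7e^{-4/h}+2L^2e^{-2ph}$. Integrate from $0$ to $\ln\sigma$, sum over $\sigma$, and use Eqn.~(\ref{eqn:sum}).
\end{proof}

We have $e^{-2ph}\le(\epsilon/(2NL))^4$ and $e^{-4/h}\le(\epsilon/(2NL))^{8C_1}$. So the error in Lemma~\ref{lem:quad} is at most $\epsilon/2$ when $C_1$ is large.

Apply Theorem~\ref{thm:sig} with $\delta=1/20$. With probability at least $0.9$, we have $\sigma_{\min}(K)\ge1/(400n^2)$ and
\[
h\abs{\sig K-\frac2\pi\tr\arctan H}\le80c_0h\ln(n+2)\le\frac\epsilon2 .
\]
The last inequality holds for a large enough absolute constant $C_1$, because $n=O(C_1N\Gamma^2/\epsilon)$ and hence $\ln(n+2)=O(\Gamma+\ln C_1)$.

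On this event, all eigenvalues of $3200n^3$ times the real form of $K$ have magnitude at least $8n$. Rounding changes this matrix, which has order $2n$, by at most $4n$ in spectral norm. By Weyl's inequality no eigenvalue changes sign, and every eigenvalue of $G$ has magnitude at least $1$. Theorem~\ref{thm:test} then shows that all $u$ tests are correct with probability at least $0.9$. In that case the binary search finds $\nu$, and $\sig K=n-\nu$ because the real form doubles each eigenvalue. Thus $\tilde D=h(n/4-\sig K)$, and the two error bounds add up to $\epsilon$. The success probability is at least $0.8$.

\paragraph{Running Times.}
We have $N/\epsilon\le n=\tO(N/\epsilon)$ and, since $m\ge N$, $\nnz(G)=O(\nnz(H)+n)=\tO(m/\epsilon)$. Since $a_j\le\sqrt2\,e\,(2NL/\epsilon)^2$, the norm of $G$ is $(NL/\epsilon)^{O(1)}$. Computing $G$ requires only $O(\Gamma)$ bits of each $a_j$ and of the angle of $\zeta$. There are $u=O(\Gamma)$ queries, and the remaining bounds follow from Theorem~\ref{thm:test}.

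\subsection{Proofs of Corollaries~\ref{cor:equiv} and~\ref{cor:sparse}}

For fixed $t$ and $L=N^{O(1)}$, every query in Theorem~\ref{thm:main} is $d^{O(1)}$-bounded, because $d\ge N/\epsilon$. Taking $t=1$ gives the first part of Corollary~\ref{cor:equiv}, and taking $t>1/\eta$ gives the second.

For the third part, let $A$ be $L$-bounded with $L$ an integer. If $A_{(i)}=0$, then $\ell_i=0$. Otherwise $\ell_i\ge\norm{A_{(i)}}^2/L^2\ge1/L^2$. Let $A'$ be $A$ with the row $LA_{(i)}$ appended. By Eqn.~(\ref{eqn:update}),
\[
\frac1{L^2}\cdot\frac{\abs{\det T(A')}}{\abs{\det T(A)}}=\ell_i+\frac1{L^2}\in[\ell_i,2\ell_i].
\]
Both augmented matrices are $L^{O(1)}$-bounded and have $O(\nnz(A))$ nonzero entries. Estimating both logarithms to within $1$ therefore gives $\ell_i$ to within a factor $2e^2$.

Kelner's solver performs (O3) in time $\tO(\nnz(A)\,d)$ on polynomially bounded inputs. The matrix in the first part of Corollary~\ref{cor:sparse} is $N^{O(1)}$-bounded, so that part follows from Theorem~\ref{thm:main} with $t>1/\eta$.

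For the second part, let $G$ be $M$ multiplied by a suitable integer $N^{O(1)}$. It suffices to find $\lambda_k(G)$ to within $2$. Run Algorithm~\ref{alg:test} on $G-\tau I$ for an integer $\tau$. Except with probability $2\delta$, the answer ``positive'' implies $\lambda_k(G)\ge\tau$, and the answer ``negative'' implies $\lambda_k(G)<\tau+1$. Bisection with $O(\ln N)$ calls and $\delta=\Theta(1/\ln N)$ finds a $\tau$ with answer ``positive'' such that $\tau+1$ has answer ``negative''. Then $\tau\le\lambda_k(G)<\tau+2$.

\section{Extending our algorithm to traces of matrix products}
\label{sxn:traces}

The determinant is one example of a sum over the whole spectrum. In this section we treat another, which is closer to matrix multiplication.

\begin{theorem}
\label{thm:trace}
Fix $k$. Let $W_1,\ldots,W_k$ be $N\times N$ integer matrices of norm at most $L$, with at most $m$ nonzero entries in total, where $m\ge N$. With probability at least $0.8$, $\tr(W_1\cdots W_k)$ can be approximated to within $\epsilon L^k$ using $\tO(1)$ oracle queries. The queries and the remaining running time obey the bounds of Theorem~\ref{thm:main}.
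\end{theorem}

\begin{proof}
Let $X$ be the $kN\times kN$ block matrix with $W_i/L$ in block $(i,i+1)$, indices taken modulo $k$, and zeros elsewhere. Then $\norm X\le1$ and $\tr X^k=k\tr(W_1\cdots W_k)/L^k$. For an integer $q>2k$, let $z_j=\frac12e^{2\pi\mathrm ij/q}$. The expansion $\ln\abs{\det(I-zX)}=-\sum_{l\ge1}\operatorname{Re}(z^l)\tr(X^l)/l$ gives
\[
\frac1q\sum_{j=1}^q\cos\frac{2\pi jk}q\,\ln\abs{\det(I-z_jX)}
=-\frac12\sum_{\substack{l\ge1\\ l\equiv\pm k\ (\mathrm{mod}\ q)}}\frac{\tr X^l}{2^l\,l}.
\]
The term $l=k$ equals $-2^{-k-1}\tr(W_1\cdots W_k)/L^k$, and the other terms total at most $kN2^{k-q}$ in magnitude. So for $q=O(\ln(N/\epsilon))$ it suffices to estimate each logarithm to within $\epsilon2^{-k-3}$.

The real form of $I-z_jX$ has determinant $\abs{\det(I-z_jX)}^2$ and singular values in $[1/2,3/2]$. Multiply it by an integer $\Delta$ and round its nonzero entries to within $2$. Rounding moves each singular value by at most $4kN$. Hence, for a large enough $\Delta=O(N^2/\epsilon)$, the result is $2\Delta$-bounded, and its log-determinant is within $\epsilon2^{-k-3}$ of $2\ln\abs{\det(I-z_jX)}+2kN\ln\Delta$. Apply Theorem~\ref{thm:main} to each of these $q$ matrices with accuracy $\epsilon2^{-k-3}$, taking the median of $O(\ln q)$ runs.
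\end{proof}

For three random sign matrices we may take $L=O(\sqrt N)$. The theorem then estimates the signed triangle count $\tr(W_1W_2W_3)$ to within $\epsilon N^{3/2}$, an $\epsilon$ fraction of its standard deviation. One random quadratic form has error of order $N^2$ on this problem.

\section{Discussion}
\label{sxn:discussion}

We close with two further consequences and with the question that our reduction leaves open.

\subsection{An application to counting spanning trees}

The number of spanning trees of a connected graph is the determinant of its reduced Laplacian, which is polynomially bounded. Laplacian systems can be solved in nearly linear time, but the published algorithms that we know for approximating this count take superlinear time on sparse graphs~\cite{DPPR17,LPY25}. By Corollary~\ref{cor:equiv}, a nearly linear time algorithm for one leverage score of a general sparse, polynomially bounded matrix would count spanning trees to within a factor $1\pm\epsilon$ in time $O((m/\epsilon)^{1+\eta})$. Our queries are not Laplacian, so existing Laplacian solvers do not suffice for this.

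\subsection{Extension to streaming environments}

The streaming algorithms of~\cite{DMMW12} use space polynomial in $d$. Quadratic lower bounds are known for exact singularity testing~\cite{LSWW14}. Our reduction gives an unconditional bound of nearly this strength for approximating the coherence of polynomially conditioned matrices.

\begin{corollary}
Suppose that a randomized algorithm solves (O1) or (O2) on polynomially bounded inputs given as streams of additive updates to entries, using $P(d)$ passes and $s(d)$ bits of space. Then $P(d)s(d)\ge d^2/(\ln d)^{O(1)}$ for infinitely many $d$.
\end{corollary}

\begin{proof}
Let Alice and Bob hold $N\times N$ sign matrices $X$ and $Y$. Deciding whether $\tr(XY^T)\ge N$ or $\tr(XY^T)\le-N$ is the Gap-Hamming problem, which needs $\Omega(N^2)$ bits of randomized communication~\cite{CR12}. The players multiply both matrices entrywise by the same public random signs. This preserves the trace, and with probability $1-o(1)$ both norms are then at most $L=\lceil3\sqrt N\rceil$. So Theorem~\ref{thm:trace}, with $k=2$, $t=1$, and $\epsilon=1/20$, decides the problem.

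Given the public randomness and the earlier answers, each step in the construction of a query is affine in $(X,Y)$, except for rounding. Our proofs allow a rounding error of $2$ per entry, so each player may round his or her own share. Each query is thus the sum of a matrix known to Alice and a matrix known to Bob, and the players can run the streaming algorithm on it with $2P(d)s(d)$ bits of communication. There are $\tO(1)$ queries, each with $N\le d=\tO(N)$.
\end{proof}

\subsection{The dependence on the accuracy}

Our queries have dimension proportional to $1/\epsilon$. Suppose that this dependence could be made polylogarithmic, with the number of queries remaining polylogarithmic. Then the reduction of~\cite{MNSUW18} would show that constant-factor leverage scores of polynomially conditioned matrices are as hard as triangle detection. We do not know whether this is possible.

\end{document}
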